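# Breaking the $n^{(p-2)/(3p-2)}$ barrier for $\ell_p$ regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known algorithms for high-accuracy $\ell_p$ regression in $n$ variables, $p>2$, use about $n^{(p-2)/(3p-2)}$ weighted least squares solves. We lower this exponent for every $p>2$. As a consequence, constant-accuracy $\ell_\infty$ regression takes $\tilde O(n^{1/3-1/720})$ solves instead of $\tilde O(n^{1/3})$. The algorithm combines width reduction with Gaussian sketches that are reused across many reweightings.

## 1. Introduction

Let $\mathcal A\subseteq\mathbb R^n$ be an affine space with direction $V$, and suppose one point of $\mathcal A$ is given. We want to minimize $\|x\|_p$ over $\mathcal A$. A **solve** takes a positive diagonal matrix $D$ and one vector $g$, and returns
$$S_Dg=\arg\min_{v\in V}\ \tfrac12v^\top Dv-g^\top v .$$
For $\min_{Ax=b}\|x\|_p$, this is one linear system in $AD^{-1}A^\top$. For $\min_u\|Au-b\|_p$, it is one system in $A^\top DA$. As in earlier work, we count solves and assume exact arithmetic. Throughout,
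$$\nu=\frac12-\frac1p,\qquad \theta=\frac{\nu}{1+\nu}=\frac{p-2}{3p-2},\qquad L=\lceil\log_2n\rceil .$$

### Previous results

- Adil, Kyng, Peng and Sachdeva [1] obtained the exponent $\theta$ in 2019, and Bullins [4] obtained it concurrently for $p=4$. The journal version [2] uses $\tilde O(p\,n^\theta\log(1/\epsilon))$ solves.
- Ene, Nguyen and Vladu [9, Theorem 1.2] gave a simple reweighted least squares method with $O(p^2n^\theta\log n\log(n/\epsilon))$ solves.
- Jambulapati, Liu and Sidford [11] replaced $n$ by $\dim V$, and Manoj and Patel [12] extended this to block norms. Both keep the exponent $\theta$.
- For $p=\infty$, the exponent $1/3$ goes back to [6, 7]. The best bound is $\tilde O(n^{1/3}\epsilon^{-2/3})$; see [5, 10, 11].

I know of no earlier bound with a smaller exponent for general matrices. The acceleration rates behind $\theta$ are optimal for natural classes of proximal and ball-oracle methods [3, 5]. Those lower bounds do not cover arbitrary uses of a linear system solver.

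### New results

**Theorem 1.** Let $2<p<\infty$, $0<\mu\le\nu^2/60$ and $0<\epsilon\le1$. There is a randomized algorithm that accesses $V$ only through solves and always returns $x\in\mathcal A$ with $\|x\|_p\le(1+\epsilon)\min_{\mathcal A}\|\cdot\|_p$. Its expected number of solves is
$$O\!\left(p^2\,n^{(1-\mu)\frac{p-2}{3p-2}}\,\log^3n\,\log\frac n\epsilon\right).$$

**Corollary 2.**

(a) A $(1+\epsilon)$-approximation for $\ell_\infty$ regression takes $\tilde O(n^{1/3-1/720}\epsilon^{-2})$ solves in expectation.

(b) For fixed $1<p<2$, the bound of Theorem 1 holds with $p$ replaced by $p/(p-1)$.

The gain is polynomial but small, and I have not optimized it. The results concern the number of solves; Section 6 describes the remaining work. They do not supersede [11] when $\dim V\ll n$.

### Idea of the proof

Width reduction repeatedly forces the large coordinates of a residual to zero. With unit total energy, $T$ such steps produce residuals whose large parts have disjoint supports. Averaging these parts gives $\ell_2$ norm about $T^{-1}$ and $\ell_\infty$ norm about $T^{-3/2}$. Interpolation between these two bounds yields the exponent $\theta$.

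We keep the $\ell_2$ bound and improve the $\ell_\infty$ bound to $T^{-3/2-1/46}$. To do so, we group the steps into blocks and flatten each block's sum of residuals by a correction found in a sketch. Two difficulties arise.

1. A correction must not disturb coordinates that earlier blocks made large. Section 3 constructs cutoff matrices that achieve this using only sketches of the original operator.
2. Sketches are too expensive to redraw for every block, so they face adaptive queries. Section 4 repairs a sketch when it fails and proves that failures are rare.

## 2. The core problem

We write $\langle y,y'\rangle_G=y^\top Gy'$ and $\|y\|_G^2=\langle y,y\rangle_G$. The space of vectors supported on $W\subseteq[n]$ is $\mathbb R^W$, and $x_W$ is $x$ with its entries outside $W$ set to zero.

Let $0\prec G\preceq I$ be an unknown $n\times n$ matrix. A **call** is one of three operations: multiplying a vector by $G$, solving a system in a principal submatrix $G_{WW}$, or sampling from $\mathcal N(0,G)$. The $G$-orthogonal projection onto $\mathbb R^W$ is $P_Wy=G_{WW}^{-1}(Gy)_W$.

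Fix $c\in\mathbb R^n$ and define
$$y^W=G_{WW}^{-1}c_W\in\mathbb R^W,\qquad x^W=c-Gy^W,\qquad \mathcal E(W)=\|y^W\|_G^2 .$$
The residual $x^W$ vanishes on $W$. If $W\subseteq W'$, then $d=y^{W'}-y^W$ is $G$-orthogonal to $\mathbb R^W$, so $\|d\|_G^2=\mathcal E(W')-\mathcal E(W)$. Thus, for every $\Delta\in\mathbb R^{W'}$,
$$\langle x^W,\Delta\rangle=\langle d,\Delta\rangle_G\le\sqrt{\mathcal E(W')-\mathcal E(W)}\;\operatorname{dist}_G(\Delta,\mathbb R^W).\tag{1}$$

**Theorem 3.** Let $m,k$ be integers with $C_0L\le m\le n$ and $k\ge m^{40}$, where $C_0$ is a large absolute constant. With $O(m^{23}L^2)$ calls in expectation, one can find one of the following.

(a) A set $W$ with $|W|=O(m^{23}k)$ and $\mathcal E(W)>1$.

(b) A vector $y$ with $\|y\|_G\le2$ and $c-Gy=z+e$, where
$$\|z\|_2=O(\sqrt L\,m^{-23}),\quad \|z\|_\infty=O(\sqrt L\,m^{-35}),\quad \|e\|_2\le\|c\|_2+1,\quad\|e\|_\infty\le k^{-1/2}.$$

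Sections 3 and 4 prove this theorem. Set
$$\eta=m^{-2},\qquad t_0=\lceil\eta^{-2}\ln(2n^2)\rceil .$$
A symmetric matrix $\hat G$ is **accurate** on a pair $(y,y')$ if $|y^\top(\hat G-G)y'|\le\eta$. All pairs that we query consist of vectors of Euclidean norm at most $1$.

## 3. Cutoff matrices

The procedure $\mathrm{Cutoff}(J)$ takes a set $J\subseteq[n]$ and uses symmetric matrices $\hat G_1,\dots,\hat G_{t_0}$. It makes no calls. It starts from the $n\times n$ matrix $K=0$ and performs the following steps for $\tau=1,\dots,t_0$.

1. Put $X_{ij}=\sinh(\eta K_{ij})/\Lambda$, where $\Lambda=\sum_{i,j}\cosh(\eta K_{ij})$.
2. Let $\Phi$ be the Euclidean orthogonal projection onto the span of $\mathbb R^J$ and the eigenvectors of $X$ whose eigenvalues exceed $\eta/(|J|+1)$ in absolute value. Put $\Psi=\Psi_\tau=I-\Phi$.
3. Query $\hat G_\tau$ on all pairs $(\Phi e_i,\Psi e_j)$. Let $\hat M$ be $\Phi\hat G_\tau\Psi+\Psi\hat G_\tau\Phi$, with entries of absolute value at most $3\eta$ set to zero. If more than $2\operatorname{rank}(\Phi)/\eta^2$ nonzero entries remain, set $\hat M=0$.
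4. Replace $K$ by $K+\hat M$.

It returns $Z=\frac1{t_0}\sum_\tau\Psi_\tau$ and the set $U$ consisting of $J$ and the indices of all nonzero rows of the matrices $\hat M$.

**Lemma 4.**

(i) $0\preceq Z\preceq I$, and $Ze_i=0$ for $i\in J$.

(ii) $I-Z$ is supported on $U\times U$, and $|U|=O((|J|+1)m^{10}L)$.

(iii) If all queries are answered accurately, then every $\Delta\in\mathbb R^n$ satisfies
$$\|Z\Delta\|_G^2\le\langle\Delta,Z\Delta\rangle_G+7\eta\|\Delta\|_1^2 .$$

*Proof.* Part (i) holds for every $\Psi_\tau$, hence for $Z$.

Since $\sum|X_{ij}|\le1$, the nuclear norm of $X$ is at most $1$. Therefore $\operatorname{rank}\Phi\le2(|J|+1)/\eta$, and each round adds $O((|J|+1)\eta^{-3})$ indices to $U$. Eigenvectors of $X$ with nonzero eigenvalue are supported on $U$. This proves (ii).

For (iii), fix a round and put $M=\Phi G\Psi+\Psi G\Phi$. Then $\|M\|_F^2\le2\operatorname{rank}\Phi$. Also $2M=G-(\Psi-\Phi)G(\Psi-\Phi)$ is a difference of two matrices between $0$ and $I$, so $|M_{ij}|\le1/2$.

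An entry that survives thresholding has $|M_{ij}|>\eta$, so the cap in step 3 is not triggered. Hence $|\hat M_{ij}-M_{ij}|\le5\eta$ and $|\hat M_{ij}|\le1$.

Write $\Phi=\Phi_0+\Phi_1$, where $\Phi_0$ is the spectral projection of $X$ chosen in step 2. Then $\Psi X\Phi_0=0$. The projection $\Phi_1$ has rank at most $|J|$ and is orthogonal to $\Phi_0$, so $\|X\Phi_1\|_{\rm op}\le\eta/(|J|+1)$. Thus $\Psi X\Phi$ has nuclear norm at most $\eta$, and
$$\langle X,\hat M\rangle\le2\operatorname{tr}(G\Psi X\Phi)+5\eta\le7\eta .$$

For $|h|\le1$ we have $\cosh(a+h)\le(1+h^2)\cosh a+h\sinh a$. So each round multiplies $\Lambda$ by at most $1+8\eta^2$. At the end, $e^{\eta|K_{ij}|}\le2n^2e^{8\eta^2t_0}$, which gives $|K_{ij}|/t_0\le9\eta$.

The average $\bar M$ of the matrices $M$ therefore has entries of absolute value at most $14\eta$. By convexity,
$$\langle\Delta,Z\Delta\rangle_G=\frac1{t_0}\sum_\tau\|\Psi_\tau\Delta\|_G^2+\frac12\Delta^\top\bar M\Delta\ \ge\ \|Z\Delta\|_G^2-7\eta\|\Delta\|_1^2.\qquad\square$$

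The potential $\Lambda$ is the standard one from multiplicative weights. Averaging low-rank projections to make cross terms small is analogous to Arveson's construction of quasicentral approximate units.

## 4. Proof of Theorem 3

### 4.1 Repairable sketches

We use the standard bound
$$\Pr\big[|\chi_s^2/s-1|>t\big]\le2e^{-st^2/8}\qquad(0<t<1).\tag{2}$$

A **sketch** consists of $s=C_1m^{18}L$ independent samples $\xi_l\sim\mathcal N(0,G)$, where $C_1$ is a large constant, together with a *repair space*, initially $\{0\}$. Let $Q$ be the $G$-orthogonal projection onto the repair space. The sketch defines a positive semidefinite matrix $\hat G$ by
$$\|w\|_{\hat G}^2=\|Qw\|_G^2+\frac1s\sum_l\langle\xi_l,(I-Q)w\rangle^2 .$$
To **repair** the sketch at $w$, we add $w$ to the repair space and compute $Gw$. This costs one call and keeps $\hat G$ explicitly known.

### 4.2 The algorithm

Let $x^{\rm top}$ keep the $k$ entries of $x$ of largest absolute value (all entries if $k\ge n$), and let $x^{\rm tail}=x-x^{\rm top}$. Then
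$$\|x^{\rm tail}\|_\infty\le\|x^{\rm top}\|_2/\sqrt k,\qquad\|x^{\rm tail}\|_2\le\|x\|_1/\sqrt k.\tag{3}$$
Put
$$B=m^{22},\qquad\lambda=8\sqrt{10L/B},\qquad\rho=5\lambda/m .$$

Draw $mt_0+1$ independent sketches and number them. Initialize $W=F=\emptyset$ and $\zeta=\bar y=0$. The algorithm runs in **blocks**. Every block uses each sketch once, in numerical order, and consists of four steps.

**Step 1: prepare corrections.** Let $E=\mathbb R^F+\mathbb R\bar y$, with $G$-orthogonal projection $P_E$. Let $h$ be the $G$-unit vector along $(I-P_F)\bar y$, or $h=0$ if that vector vanishes. Starting from $J=\emptyset$, do the following for $t=1,\dots,m$.

- Compute $(Z_t,U_t)=\mathrm{Cutoff}(J)$ using the next $t_0$ sketches.
- Draw $O(L)$ fresh samples $\xi\sim\mathcal N(0,G)$. Let $a_i$ be the average of $\langle P_F^\top\xi,Z_te_i\rangle^2$. This estimates $\|P_FZ_te_i\|_G^2$.
- Put $H_t'=\{i:a_i>\eta^2\}$ and $H_t''=\{i:|\langle h,Z_te_i\rangle_G|>\eta\}$. Add $H_t=H_t'\cup H_t''$ to $J$.
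- Let $Y_t$ be $Z_t$ with the columns indexed by $H_t$ set to zero.

Add $F$ and all the sets $U_t$ and $H_t$ to $W$. Put $\bar Y=\frac1m\sum_tY_t$. Let $\mathcal D$ be the convex hull of the columns of $\pm Y_1,\dots,\pm Y_m$.

Let $\hat G$ now denote the last sketch. Query it on all pairs formed from the columns of $I,Z_1,\dots,Z_m$. Define a norm by
$$N(\Delta)^2=\|\bar Y\Delta\|_{\hat G}^2+m^{-2}\|\Delta\|_{L/(L-1)}^2 .$$
Let $N^*$ be its dual norm, and let $\Gamma$ be the gradient of $\frac12(N^*)^2$.

**Step 2: reduce width.** Put $W_1=W$. For $t=1,\dots,m$, set
$$x_t=x^{W_t},\qquad u_t=x_1+\dots+x_t .$$
Form $W_{t+1}$ by adding to $W_t$ the supports of $x_t^{\rm top}$, $\Gamma(x_t)^{\rm top}$ and $\Gamma(u_t)^{\rm top}$.

Write $\delta_t^2=\mathcal E(W_{t+1})-\mathcal E(W_t)$ and $\delta^2=\sum_t\delta_t^2$. Set $W=W_{m+1}$. If $\mathcal E(W)>1$, stop and return $W$.

**Step 3: flatten.** Look for a solution of the convex feasibility problem
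$$y_0\in m\mathcal D,\qquad\|y_0\|_{\hat G}\le1,\qquad\|u_m/\lambda-\hat Gy_0\|_\infty\le1/m.\tag{4}$$
If one exists, put $y=\lambda(I-P_E)y_0$ and $q=\sum_tx_t^{\rm top}-Gy$. **Accept** the block if $\|y\|_G\le2\lambda$ and $\|q\|_\infty\le\rho$. On acceptance, update
$$\zeta\leftarrow\zeta+q,\qquad\bar y\leftarrow\bar y+y,\qquad F\leftarrow\{i:|\zeta_i|>\rho\}.$$

**Step 4: audit.** This step runs only if the block was not accepted and $\delta^2\le1/B$. Each pair $(v,v')$ queried in the block gives two *test vectors* $w=(v\pm v')/2$. Estimate all the values $\|w\|_G^2$ from one set of $O(m^4L)$ fresh samples. Find a test vector for which this estimate and the value given by the queried sketch differ by more than $3\eta/8$. Repair that sketch at $w$.

After $B$ accepted blocks, return
$$y_{\rm out}=\frac1{mB}\Big(\bar y+\sum_{\text{accepted blocks}}\ \sum_{t=1}^my^{W_t}\Big).$$

Restart with new randomness if $3B$ blocks pass without an output, if an audit finds nothing, or if the size bound or call bound of Theorem 3 is exceeded.

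### 4.3 Correctness

Taking $\Delta=x_t^{\rm top}$ in (1), and then using (3), gives
$$\|x_t^{\rm top}\|_2\le\delta_t,\qquad\|x_t^{\rm tail}\|_\infty\le\delta_t/\sqrt k.\tag{5}$$

**Lemma 5.** The set $F$ only grows, and $|F|\le m^{24}$. The vector $y_{\rm out}$ satisfies Theorem 3(b).

*Proof.* In an accepted block, $y$ is $G$-orthogonal to $E$. So $(Gy)_F=0$ and $\langle y,\bar y\rangle_G=0$. Each $x_t$ also vanishes on $F$, so $q_F=0$. A coordinate of $\zeta$ therefore never changes once it enters $F$. Hence $F$ only grows and $\|\zeta\|_\infty\le2\rho$. Orthogonality also gives $\|\bar y\|_G\le2\lambda\sqrt B$.

Over the whole run, the vectors $x_t^{\rm top}$ have disjoint supports. By (5), those from accepted blocks have total squared norm at most $1$. Consequently
$$\|\zeta\|_2\le1+2\lambda\sqrt B\le3\lambda\sqrt B,\qquad|F|\le\|\zeta\|_2^2/\rho^2\le m^2B .$$

Finally, $\|y_{\rm out}\|_G\le2$ and $c-Gy_{\rm out}=\zeta/(mB)+e$, where $e$ is an average of the vectors $x_t^{\rm tail}$. The bounds on $e$ follow from (5) and $\|x_t\|_2\le\|c\|_2+1$. The bounds on $z=\zeta/(mB)$ follow from $\lambda=O(\sqrt L\,m^{-11})$. $\square$

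### 4.4 Accurate blocks make progress

Let $\Omega$ be the event that every $a_i$ is correct within a factor $2$ and every audit estimate is correct within $\eta/8$. These estimates use fresh samples, and there are $n^{O(1)}$ of them. By (2), $\Pr[\Omega]\ge0.9$. Assume $\Omega$ throughout this subsection.

We record three properties of Step 1.

*Disjointness.* The sets $H_1,\dots,H_m$ are disjoint, because $Z_te_i=0$ whenever $i$ is already in $J$.

*Near-orthogonality to $E$.* For $i\notin H_t$ we have $\|P_EZ_te_i\|_G^2\le2\eta^2+\eta^2$. Hence
$$\|P_Ev\|_G\le2\eta\qquad\text{for all }v\in\mathcal D.\tag{6}$$

*Sizes.* The matrix $P_F^\top GP_F\preceq I$ has rank $|F|$, so $\sum_i\|P_FZ_te_i\|_G^2\le|F|$. Also $\|Z_tGh\|_2\le1$. It follows that
$$|H_t'|\le2m^{28},\qquad|H_t''|\le m^4.\tag{7}$$
Thus $|J|=O(m^{29})$ and $|U_t|=O(m^{39}L)$. After $3B$ blocks, $|W|=O(m^{62}L+m^{23}k)=O(m^{23}k)$.

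Call a block **accurate** if all its sketch queries are answered accurately. The next proof is a Blackwell-type approachability argument.

**Lemma 6.** In an accurate block, $N^*(u_m)^2\le10L\delta^2$.

*Proof.* We have $\|\Delta\|_1\le2\|\Delta\|_{L/(L-1)}\le2mN(\Delta)$. The vector $\Delta-\bar Y\Delta$ is supported on $W_1$. Therefore
$$\operatorname{dist}_G(\Delta,\mathbb R^{W_t})^2\le\|\bar Y\Delta\|_G^2\le\|\bar Y\Delta\|_{\hat G}^2+\eta\|\Delta\|_1^2\le4N(\Delta)^2.\tag{8}$$
Splitting $x_t$ into top and tail, and using (3) and (5), gives
$$|\langle x_t,\Delta^{\rm tail}\rangle|\le2\delta_t\|\Delta\|_1/\sqrt k\le4m\delta_tN(\Delta)/\sqrt k.\tag{9}$$

For $1<r\le2$, the function $\frac12\|\cdot\|_r^2$ is $(r-1)$-strongly convex in $\|\cdot\|_r$. So $\frac12N^2$ is $(1/L)$-strongly convex in $N$. By the duality between strong convexity and smoothness,
$$N^*(u+x)^2\le N^*(u)^2+2\langle\Gamma(u),x\rangle+L\,N^*(x)^2.\tag{10}$$
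Moreover, $N(\Gamma(x))=N^*(x)$ and $\langle\Gamma(x),x\rangle=N^*(x)^2$.

Take $\Delta=\Gamma(x_t)$. Bound its top using (1), (3) and (8), and its tail using (9). This gives
$$N^*(x_t)^2\le\delta_t\,(2+6m/\sqrt k)\,N^*(x_t).$$
Hence $N^*(x_t)\le3\delta_t$, and so $N^*(u_t)\le3\sqrt m\,\delta$.

The vector $x_t$ vanishes on the support of $\Gamma(u_{t-1})^{\rm top}$, where $u_0=0$. By (9),
$$2\sum_t|\langle\Gamma(u_{t-1}),x_t\rangle|\le24m^2\delta^2/\sqrt k\le\delta^2 .$$
Summing (10) yields $N^*(u_m)^2\le(9L+1)\delta^2$. $\square$

**Lemma 7.** An accurate block that reaches Step 3 with $\delta^2\le1/B$ is accepted.

*Proof.* Consider the compact convex set
$$\mathcal K=\{\hat Gv+e:\ v\in m\mathcal D,\ \|v\|_{\hat G}\le1,\ \|e\|_\infty\le1/m\}.$$
Its support function is $h_{\mathcal K}(\Delta)=\max_v\langle\Delta,v\rangle_{\hat G}+\|\Delta\|_1/m$. We claim that $N\le8h_{\mathcal K}$.

Suppose $h_{\mathcal K}(\Delta)\le1$. Then $\|\Delta\|_1\le m$, so $\eta\|\Delta\|_1^2\le1$. Put
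$$v_t=Y_t\Delta=Z_t(\Delta-\Delta_{H_t})\in m\mathcal D,\qquad\alpha_t=\|v_t\|_{\hat G},\qquad\beta_t=\|\Delta_{H_t}\|_1 .$$
Lemma 4(iii), applied to $\Delta-\Delta_{H_t}$, gives $\|v_t\|_G^2\le\langle\Delta,v_t\rangle_G+\beta_t\|v_t\|_G+7$. Hence
$$\|v_t\|_G^2\le2\langle\Delta,v_t\rangle_G+\beta_t^2+14 .$$

Replacing $G$ by $\hat G$ changes each of $\|v_t\|_G^2$ and $\langle\Delta,v_t\rangle_G$ by at most $1$. The vector $v_t/\max(1,\alpha_t)$ is admissible in the definition of $\mathcal K$, so $\langle\Delta,v_t\rangle_{\hat G}\le\max(1,\alpha_t)$. Thus
$$\alpha_t^2\le2\max(1,\alpha_t)+\beta_t^2+17,\qquad\text{and so}\qquad\alpha_t\le\beta_t+6 .$$
Since the sets $H_t$ are disjoint, $\sum_t\beta_t\le m$. Averaging over $t$ gives $\|\bar Y\Delta\|_{\hat G}\le7$, hence $N(\Delta)\le8$. This proves the claim.

By separation, the unit ball of $N^*$ lies in $8\mathcal K$. Lemma 6 now gives $u_m\in\lambda\mathcal K$, so (4) is feasible.

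Let $y_0$ be any solution of (4). Accuracy gives $\|y_0\|_G^2\le2$ and $\|(\hat G-G)y_0\|_\infty\le1/m$. By (6), $\|GP_Ey_0\|_\infty\le2/m$. Therefore $\|y\|_G\le2\lambda$ and $\|u_m-Gy\|_\infty\le4\lambda/m$. By (5), removing the tails of the $x_t$ changes each coordinate by at most $\sqrt{m/(Bk)}\le\lambda/m$. Thus $\|q\|_\infty\le\rho$. $\square$

### 4.5 Audits are rare

We use a description-length union bound, in the spirit of adaptive data analysis [8].

**Lemma 8.** With probability at least $0.8$, the event $\Omega$ holds, every audit makes a repair, and each sketch is repaired fewer than $m^{13}$ times.

*Proof.* Assume $\Omega$. By Lemma 7, an audited block contains an inaccurately answered pair. By polarization, the sketch errs by more than $\eta/2$ on the squared norm of one of its two test vectors. So the audit finds a discrepancy above $3\eta/8$.

On whichever vector $w$ the audit selects, the sketch errs by more than $\eta/4$. Since $\|w\|_G\le1$, the vector $\hat w=(I-Q)w/\|(I-Q)w\|_G$ satisfies
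$$\Big|\frac1s\sum_l\langle\xi_l,\hat w\rangle^2-1\Big|>\eta/4.\tag{11}$$
The vectors $\hat w$ from successive repairs of one sketch are $G$-orthonormal.

Define the **record** of a run to contain, for each block:

- the indices added to $F$;
- the sets $H_1'',\dots,H_m''$;
- the label of the repair, if any: the sketch number, the position of the pair in its query list, and the sign.

Each label has $O(L)$ bits. By Lemma 5 and (7), there are $\exp(O(Bm^5L))=\exp(O(m^{27}L))$ possible records.

Fix a record and a sketch number $\tau$. Condition on the samples of sketches $1,\dots,\tau-1$ and on all the fresh samples for Step 1, which we regard as drawn in advance.

Within a block, the query list of a sketch depends only on $F$, the sets $H_t''$, these fresh samples, and the current matrices of lower-numbered sketches. A repair space depends only on that sketch's earlier query lists and repair labels. Induct over blocks, and over sketch numbers within each block. It follows that all query lists and repair vectors of sketch $\tau$ are determined without using its own samples.

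If the record prescribes at least $m^{13}$ repairs of sketch $\tau$, then the first $m^{13}$ vectors $\hat w$ are therefore fixed and $G$-orthonormal. The numbers $\langle\xi_l,\hat w\rangle$ are independent standard Gaussians. By (2), the probability that (11) holds for all these vectors is at most
$$\big(2e^{-s\eta^2/128}\big)^{m^{13}}\le\exp(-C_1m^{27}L/256).$$
For large $C_1$, a union bound over records and sketches gives probability at most $0.1$. $\square$

On the event of Lemma 8, there are $O(m^{18}L)<B$ audits. At most $B$ blocks are accepted. Fewer than $B$ nonfinal blocks have $\delta^2>1/B$, because $\mathcal E(W)\le1$ until the run stops. So the run produces an output within $3B$ blocks.

Drawing the sketches costs $(mt_0+1)s=O(m^{23}L^2)$ calls. The blocks cost $O(BmL)$ calls, and the audits cost $O(m^{22}L^2)$. A run thus finishes without restarting with probability at least $0.8$. Every output is valid, by Lemma 5 and the restart rule. This proves Theorem 3. $\square$

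## 5. Proof of Theorem 1

We place Theorem 3 inside the width reduction and iterative refinement scheme of [1, 2]. Let $m=\lfloor n^\mu\rfloor$. If $n$ is bounded or $m<C_0L$, then $n^{\mu\theta}=O(L^{1/3})$, and the bound of [9] quoted in Section 1 already implies Theorem 1. So assume that $n$ is large and $m\ge C_0L$.

### 5.1 A weak solver

**Lemma 9.** Let $\Theta\succeq0$ be diagonal. With $O((n/m)^\theta L^2)$ solves in expectation, one can do one of the following:

- correctly report that no $x\in\mathcal A$ has $\|x\|_\Theta\le1$ and $\|x\|_p\le1$;
- find $x\in\mathcal A$ with $\|x\|_\Theta\le\kappa$ and $\|x\|_p\le p\kappa$, where $\kappa=O(\sqrt L)$.

*Proof.* Set
$$\gamma=m^{-23-24\nu},\qquad\sigma=\tfrac12n^{-\nu},\qquad T_0=(\gamma n^\nu)^{1/(1+\nu)}=(n/m)^\theta m^{-23},$$
$$T=\lceil T_0\rceil,\qquad k=\big\lceil(T^{1/p}/\gamma)^{1/\nu}\big\rceil\ge m^{70}.$$
Then $\sigma/\gamma=\frac12T_0^{-1-\nu}$. Since $4\nu\theta\ge8\nu^2/3\ge160\mu$, we also have
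$$T_0^{4\nu}\ge n^{4\nu\theta}m^{-48}\ge m^{112}.\tag{12}$$

Maintain vectors $w$ and $\beta$, initially $w_i=n^{-1/p}$ and $\beta=0$. Both will only increase. Put
$$R=\Theta+\operatorname{diag}(w^{p-2}+\beta)\succeq n^{-2\nu}I .$$
In each iteration, compute $x=\arg\min_{\mathcal A}\|\cdot\|_R$. If $\|x\|_R^2>4$, report infeasibility. Otherwise apply Theorem 3 to
$$G=\sigma^2S_R+\gamma^2I,\qquad c=\sigma\sqrt T\,x .$$
Since $0\preceq S_R\preceq R^{-1}$, we have $0\prec G\preceq I$. Also $\|c\|_2\le\sqrt T$.

*Each call costs one solve.* This is clear for multiplication. For independent standard Gaussian vectors $g,g'$, the vector $\sigma S_RR^{1/2}g+\gamma g'$ has covariance $G$, because $S_RRS_R=S_R$. For a system in $G_{WW}$ with right side $c_W$, use one solve to find the minimizer $v$ of
$$\min_{v\in V}\ \|v\|_R^2+\gamma^{-2}\|(c-\sigma v)_W\|_2^2 .\tag{13}$$
Put $y=\gamma^{-2}(c-\sigma v)_W$. Optimality says $v=\sigma S_Ry$, so $(Gy)_W=c_W$. This works for any right side. It also shows that the value of (13) is $\|y\|_G^2=\mathcal E(W)$.

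*Outcome (a).* Add $(\sigma/\gamma)^2\mathbf 1_W$ to $\beta$. Since $x$ is $R$-orthogonal to $V$, formula (13) shows that $\min_{\mathcal A}\|\cdot\|_R^2$ rises by $\mathcal E(W)/T>1/T$. So this outcome occurs at most $4T+1$ times.

Using $2/p=1-2\nu$ and (12), each increment has $\ell_{p/(p-2)}$ norm
$$(\sigma/\gamma)^2|W|^{2\nu}=O\big(T^{-2-2\nu}\,m^{46\nu}\,T^{2/p}\gamma^{-2}\big)=O(T^{-1-4\nu}m^{93})=O(T^{-1}m^{-19}).$$
Hence $\|\beta\|_{p/(p-2)}\le1$ throughout.

*Outcome (b).* Put $q=x-\sigma S_Ry/\sqrt T\in\mathcal A$. Since $\|\sigma S_Ry\|_R\le\|y\|_G\le2$, we have $\|q\|_R\le4$. Moreover,
$$\sigma\sqrt T\,q=z+e+\gamma^2y .$$
The inequality $\|\cdot\|_p\le\|\cdot\|_2^{2/p}\|\cdot\|_\infty^{2\nu}$ gives $\|z\|_p=O(\sqrt L\,\gamma)$ and $\|e\|_p\le2\gamma$. Also $\|\gamma^2y\|_p\le\gamma\|y\|_G\le2\gamma$. Thus
$$\|q\|_p\le\kappa_0T^{1-1/p}\qquad\text{for some fixed }1\le\kappa_0=O(\sqrt L).$$

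Add $\alpha|q|$ to $w$, where $\alpha=1/(20p\kappa_0T)$. For $a,h\ge0$, separating the cases $h\le a/p$ and $h>a/p$ shows that
$$(a+h)^p\le a^p+3pa^{p-1}h+(2ph)^p .$$
By Cauchy–Schwarz, $\langle w^{p-1},|q|\rangle\le\|w\|_p^{p/2}\|q\|_R$. So, as long as $\|w\|_p^p\le2$, the update increases $\|w\|_p^p$ by at most
$$12\sqrt2\,p\alpha+(2p\alpha\kappa_0)^pT^{p-1}\le1/T .$$

Stop after $T$ outcomes of type (b). Then $\|w\|_p^p\le2$ holds throughout. Return the average $\bar q$ of the vectors $q$. It satisfies $\|\bar q\|_\Theta\le4$ and $\|\bar q\|_p\le\|w\|_p/(\alpha T)\le40p\kappa_0$. Take $\kappa=40\kappa_0$.

Finally, suppose some $x^*\in\mathcal A$ has $\|x^*\|_\Theta\le1$ and $\|x^*\|_p\le1$. Hölder's inequality gives
$$\|x^*\|_R^2\le1+\|w\|_p^{p-2}+\|\beta\|_{p/(p-2)}\le4 .$$
So a report of infeasibility is always correct. The expected cost is $O(Tm^{23}L^2)=O((n/m)^\theta L^2)$. $\square$

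### 5.2 Iterative refinement

Let $f=\|\cdot\|_p^p$, with minimizer $x^*$ and minimum $f^*$ on $\mathcal A$. At a point $x\in\mathcal A$, put $g=\nabla f(x)$ and $\Theta=\operatorname{diag}(|x|^{p-2})$. We use the following inequality from [2, Section 2]: for all $\Delta$,
$$\tfrac p8\|\Delta\|_\Theta^2+2^{-p-1}\|\Delta\|_p^p\ \le\ f(x+\Delta)-f(x)-\langle g,\Delta\rangle\ \le\ 2p^2\|\Delta\|_\Theta^2+p^p\|\Delta\|_p^p.\tag{14}$$

Maintain a number $M$ with $f(x)-f^*\le2M$, and rescale so that $M=1$. If $g\perp V$, then $x$ is optimal. Otherwise apply Lemma 9 to the affine space $\{\Delta\in V:\langle g,\Delta\rangle=-1/4\}$. Its solve operator is
$$S_D-\frac{S_Dgg^\top S_D}{g^\top S_Dg},$$
which costs two solves for $V$.

Suppose $f(x)-f^*\ge1$. Let $\Delta^*=x^*-x$, and let $D^*$ be the middle expression of (14) at $\Delta^*$. Then
$$a:=-\langle g,\Delta^*\rangle=f(x)-f^*+D^*\ge\max(1,D^*).$$
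By the lower bound in (14), the point $\Delta^*/(4a)$ of our affine space has both norms at most $1$. A report of infeasibility therefore implies $f(x)-f^*<1$, and we may halve $M$.

If Lemma 9 instead returns $\Delta$, move to $x+t\Delta$ with $t=1/(64p^2\kappa^2)$. By the upper bound in (14),
$$f(x+t\Delta)-f(x)\le-t/4+t/32+(64\kappa)^{-p}\le-t/8 .$$
So $M$ is halved after every $O(p^2L)$ applications of Lemma 9.

Suppose we start with $f(x)\le n^{O(1)}f^*$ and $M=f(x)/2$. Then $O(\log(n/\epsilon))$ halvings give $f(x)\le(1+\epsilon)f^*$, at an expected cost of
$$O\big(p^2n^{(1-\mu)\theta}L^3\log(n/\epsilon)\big)\text{ solves}.$$

It remains to find such a starting point. We use the homotopy of [2]. For $p\le6$, the least squares solution has $f(x)\le n^2f^*$. For $p>6$, recursively find $x$ whose value $\|x\|_{p/2}^{p/2}$ is within a factor $2$ of optimal. Then
$$f(x)\le\|x\|_{p/2}^p\le4\|x^*\|_{p/2}^p\le4nf^* .$$
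In the recursive call use $\mu'=\min(\mu,\nu'^2/60)$, where $\nu'>1/6$ is the parameter for $p/2$. The function $(1-\nu^2/60)\,\nu/(1+\nu)$ is increasing on $(0,1/2]$, so the exponent of $n$ does not increase. The factor $p^2$ makes the recursive costs a geometric series. This proves Theorem 1. $\square$

### 5.3 Proof of Corollary 2

(a) Apply Theorem 1 with $p=4L/\epsilon$, accuracy $\epsilon/4$ and $\mu=\nu^2/60$. The result is within a factor $(1+\epsilon/4)n^{1/p}\le1+\epsilon$ of optimal in $\ell_\infty$. By the monotonicity just noted, the exponent of $n$ is at most $\frac13(1-\frac1{240})$.

(b) We use standard duality, as in [1]. Assume $0\notin\mathcal A$, fix $x_0\in\mathcal A$, and put $q=p/(p-1)$. Minimize $\|y\|_q$ over $\{y\in V^\perp:\langle y,x_0\rangle=1\}$. The solve operator of $V^\perp$ is $D^{-1}-D^{-1}S_{D^{-1}}D^{-1}$, and the extra constraint is handled as in Section 5.2.

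Let $y^*$ be the minimizer, and scale the problem so that $\|y^*\|_q=1$. Put $\phi(y)=|y|^{q-2}y/\|y\|_q^q$. The optimality conditions give $\phi(y^*)\in\mathcal A$, and Hölder's inequality shows that it minimizes the $\ell_p$ norm there.

If $\|y\|_q^q\le1+\xi$, then (14) gives $\|y-y^*\|_q^q\le2^{q+1}\xi$. Near the unit sphere, $\phi$ is $O_q(1)$-Lipschitz from $\ell_q$ to $\ell_p$. So for $\xi=(\epsilon/n)^{O_q(1)}$, the Euclidean projection of $\phi(y)$ onto $\mathcal A$ is a $(1+\epsilon)$-approximation. $\square$

## 6. Work outside the solves

The algorithm never reads the matrix defining $V$, and each solve has a single right-hand side. Every sketch has rank $m^{O(1)}$, and every matrix $I-Z_t$ has $m^{O(1)}$ nonzero entries. The auxiliary eigenvalue problems and convex programs can therefore be posed in dimension $n^{O(\mu)}$, with input size $n^{1+O(\mu)}$. Here $\mu>0$ may be chosen as small as desired.

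I treat these auxiliary computations as exact and make no claim about bit complexity or practical speed. In particular, when solves take nearly linear time, the auxiliary work can exceed the saving.
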